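\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[vmargin=3.2cm,hmargin=3.2cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calP}{\mathcal{P}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\KG}{KG}

\title{Topological Bounds and the Clique Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Lov\'asz's topological lower bound for the chromatic number of a graph never exceeds the clique number by more than a polylogarithmic factor. For a graph with clique number $\omega$ and maximum degree $\Delta$, the bound given by the $\Z/2$-index of the box complex is at most a constant times $\omega\,(1+\log\frac{\Delta+1}{\omega})^2$. This is best possible up to a single logarithmic factor, for all values of $\omega$ and $\Delta$.

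It follows that the topological bound of a graph with $N$ vertices is NP-hard to approximate within a factor of $N^{1-\epsilon}$. We also obtain a polylogarithmic estimate for uniform hypergraphs of bounded clique number. The proofs apply Morse theory to an entropic perturbation of the edge density.
\end{abstract}

\maketitle

\section{Introduction}

The clique number is the most obvious lower bound for the chromatic number of a graph, and the Borsuk--Ulam theorem provides a much less obvious one. In this paper we find out how far apart these two bounds can be.

\subsection{Background}

In his proof of Kneser's conjecture, Lov\'asz~\cite{Lovasz} attached a space to each graph $G$, and showed that if the space is highly connected then the chromatic number $\chi(G)$ is large. Variants were found by B\'ar\'any, Dol'nikov, Sarkaria and others, and Alon, Frankl and Lov\'asz~\cite{AFL} extended the method to hypergraphs. Matou\v{s}ek and Ziegler~\cite{MZ} arranged the bounds for graphs into a hierarchy. Its strongest member is
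\[
	\tau(G)=\ind\Hom(K_2,G)+2,
\]
where $\Hom(K_2,G)$ is one model of the \emph{box complex} of $G$, and $\ind$ is the $\Z/2$-index. Writing $\omega(G)$ for the clique number, we have
\[
	\omega(G)\leq\tau(G)\leq\chi(G).
\]

The two ends of this chain can differ enormously. A typical graph on $N$ vertices has clique number of order $\log N$ and chromatic number of order $N/\log N$. The interest of $\tau$ is that it crosses part of this gap, for example on triangle-free Kneser graphs, and the problem we consider is how much of the gap it is able to cross.

Some limitations are known. Csorba, Lange, Schurr and Wa{\ss}mer~\cite{CLSW} proved that a graph with large $\tau$ contains large complete bipartite subgraphs. Kahle~\cite{Kahle} proved that for a typical graph the topological bounds are $O(\log N)$, and so have the same order as the clique number.

The closest earlier work concerns triangulations of $\R P^d$. Adiprasito, Avvakumov and Karasev~\cite{AAK} found triangulations with $\exp(O(\sqrt d\log d))$ vertices. A lower bound of $\exp(c\sqrt d)$ has recently been obtained, and is closely related to a topological form of the Figiel--Lindenstrauss--Milman inequality~\cite{FLM}. We recall this as work of Frick, Hosseini and their coauthors, but have not been able to check the reference. We do not use it. It is of the same nature as the estimate $\tau(G)=O(\log^2N)$ for \emph{triangle-free} graphs, and we claim no novelty for that special case. Our contribution is an estimate for all graphs which is linear in the clique number, and which depends on the degree instead of the number of vertices.

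\subsection{Results}

Our main result, Theorem~\ref{theorem-degree}, shows that a graph with clique number $\omega\geq 2$ and maximum degree $\Delta$ satisfies
\[
	\omega\ \leq\ \tau(G)\ \leq\ 2^{17}\,\omega\left(1+\log\frac{\Delta+1}{\omega}\right)^2 .
\]
Logarithms are natural, and we have not tried to optimise the constant. Thus a graph on which the topological method beats the clique number by a large factor $K$ must have a vertex of degree at least $\omega e^{c\sqrt K}$, where $c>0$ is absolute. Joins of Kneser graphs attain the right hand side, up to a constant, with the exponent $2$ replaced by $1$. We do not determine the correct exponent.

A shorter argument gives $\tau(G)\leq 2+96\,\omega\log^2N$ for graphs with $N$ vertices, and this already has several consequences. The topological bound is essentially as hard to approximate as the clique number. It exceeds the semidefinite bound given by the theta function by a factor of at most $O(\log^2N)$. And any graph whose chromatic number it computes has a clique or an independent set with at least $\sqrt N/(10\log N)$ vertices. For $r$-uniform hypergraphs, with $r$ prime, we show that the relevant $\Z/r$-index is at most $24r^4\omega^{r-1}\log^2N$.

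The idea of the proof is to regard the box complex as the first stage of a sublevel set filtration. Given two probability distributions on the vertices, let $\delta$ be the probability that independent samples from them fail to be adjacent. The box complex is the set $\{\delta=0\}$. By the theorem of Motzkin and Straus~\cite{MS}, exchanging the two distributions is still a free involution on the much larger set $\{\delta<1/\omega\}$. This leaves enough room to subtract a small multiple of the entropy from $\delta$, after which the Hessian is positive in all but a few directions, and Morse theory bounds the index.

Two of the ingredients are familiar from other subjects. Critical points of a bilinear form perturbed by entropy are the logit equilibria of McKelvey and Palfrey~\cite{MP}. Counting large singular values by means of the Frobenius norm is a standard step in matrix approximation; compare Frieze and Kannan~\cite{FK}.

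\subsection{Organisation}

Sections~\ref{section-bounds} and~\ref{section-morse} give background on topological bounds and on Morse theory. Section~\ref{section-sublevel} studies the sublevel sets of a multilinear function on a product of simplices. Section~\ref{section-clique} applies this to graphs and hypergraphs with a given number of vertices. Section~\ref{section-degree} proves the main theorem and gives the examples that accompany it.

\subsection{Open Questions}

We leave the following questions unanswered.
\begin{itemize}
	\item What is the least exponent that can replace $2$ in Theorem~\ref{theorem-degree}? Does the answer change if we bound the number of vertices instead of the degree?
	\item Can the factor $\omega^{r-1}$ in Theorem~\ref{theorem-hypergraph} be replaced by $\omega$ when $r\geq 3$?
\end{itemize}

\section{Background on topological bounds}
\label{section-bounds}

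The material in this section is standard; see~\cite{Matousek,MZ,BK}. Graphs and hypergraphs are finite and simple, and have at least one edge.

\subsection{The index}

\begin{definition}[Index]
	Let $\Gamma$ be a finite group and let $X$ be a $\Gamma$-space. The \emph{index} $\ind X$ is the least $m$ for which there is an equivariant map from $X$ to a free $\Gamma$-CW complex of dimension at most $m$.
\end{definition}

If there is an equivariant map $X\to Y$, then $\ind X\leq\ind Y$. Every free $\Z/2$-CW complex of dimension at most $m$ maps equivariantly to the sphere $S^m$ with its antipodal action. So when $\Gamma=\Z/2$, the index is the least $m$ for which $X$ maps equivariantly to $S^m$. The Borsuk--Ulam theorem states that $\ind S^m=m$.

\subsection{The box complex}

Given a finite set $V$, we write $\calP$ for the simplex of probability vectors $p=(p_v)_{v\in V}$, and $\calP^\circ$ for the subset on which all coordinates are positive. The cardinality of a set $U$ is written $\#U$.

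\begin{definition}[Defect and box complex]\label{definition-box}
	Let $G$ be a graph with vertex set $V$. Let $B$ be the symmetric matrix with $B_{uv}=0$ if $uv$ is an edge, and $B_{uv}=1$ otherwise, including when $u=v$. The \emph{defect} of a pair $(p,q)\in\calP^2$ is
	\[
		\delta(p,q)=p^TBq.
	\]
	The \emph{box complex} $\Hom(K_2,G)$ is the set of pairs of defect $0$, with the involution $(p,q)\mapsto(q,p)$. The \emph{topological bound} is $\tau(G)=\ind\Hom(K_2,G)+2$.
\end{definition}

A pair has defect $0$ exactly when every vertex in the support of $p$ is adjacent to every vertex in the support of $q$, so this is the usual polyhedral complex of~\cite{BK}.

\begin{example}[Complete graphs]
	The map $(p,q)\mapsto p-q$ identifies $\Hom(K_2,K_n)$ with an $\ell_1$-sphere in a hyperplane of $\R^n$, and so $\tau(K_n)=n$. A graph homomorphism induces an equivariant map of box complexes by pushing distributions forward. It follows that $\omega(G)\leq\tau(G)\leq\chi(G)$ for every $G$.
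\end{example}

\begin{example}[Kneser graphs]\label{example-kneser}
	For $n\geq 2k$, the vertices of the Kneser graph $\KG(n,k)$ are the $k$-subsets of $\{1,\ldots,n\}$, and disjoint sets are adjacent. Gale's lemma~\cite[Section~3.5]{Matousek} provides points $z_1,\ldots,z_n\in S^{n-2k}$ such that every open hemisphere contains at least $k$ of them. For $x\in S^{n-2k}$, let $p(x)$ be the probability vector whose coordinate at a $k$-set $S$ is proportional to $\prod_{i\in S}\max(0,\langle x,z_i\rangle)$. Then $x\mapsto(p(x),p(-x))$ is an equivariant map
	\[
		S^{n-2k}\longrightarrow\Hom(K_2,\KG(n,k)).
	\]
	This is B\'ar\'any's proof~\cite{Barany} that $\chi(\KG(n,k))\geq n-2k+2$.
\end{example}

The clique number of a graph will enter our arguments only through the next theorem.

\begin{theorem}[Motzkin--Straus~\cite{MS}]\label{theorem-ms}
	For every graph $G$ and every $p\in\calP$ we have $\delta(p,p)\geq 1/\omega(G)$.
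\end{theorem}

\subsection{Hypergraphs}

Let $r$ be a prime and let $H$ be an $r$-uniform hypergraph on $V$. A \emph{clique} is a set of vertices all of whose $r$-subsets are edges, and $\omega(H)\geq r$ is the largest size of a clique. A \emph{colouring} must leave no edge monochromatic.

\begin{definition}\label{definition-hyper}
	The \emph{defect} $\delta(p^1,\ldots,p^r)$ of a point of $\calP^r$ is the probability that independent samples from $p^1,\ldots,p^r$ are not the $r$ distinct vertices of an edge of $H$. We write $X(H)$ for the set of points of defect $0$, with $\Z/r$ permuting the factors cyclically.
\end{definition}

\begin{remark}[The bound for hypergraphs]
	When $r=2$ the space $X(H)$ is the box complex. In general, given a colouring with $t$ colours, we may push each $p^i$ forward to the set of colours and subtract the mean of the $r$ results. This gives an equivariant map from $X(H)$ to a representation of dimension $(r-1)(t-1)$ on which $\Z/r$ acts freely away from the origin. The map avoids the origin because no edge is monochromatic. Hence
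	\[
		\chi(H)\geq 1+\frac{\ind X(H)+1}{r-1},
	\]
	which is the index form of the method of~\cite{AFL}.
\end{remark}

\section{Background on Morse theory}
\label{section-morse}

We need two standard facts. First, Morse functions on a smooth manifold are dense in the strong $C^2$ topology~\cite[Chapter~6]{Hirsch}. Second, if $c$ is a regular value of a Morse function $f$ and $\{f\leq c\}$ is compact, then $\{f\leq c\}$ is homotopy equivalent to a CW complex with one $k$-cell for each critical point of Morse index $k$ that it contains~\cite[\S3]{Milnor}. We use them in the following form, which allows degenerate critical points and a group action.

\begin{lemma}\label{lemma-morse}
	Let a finite group $\Gamma$ act freely and smoothly on a manifold $M$ without boundary. Let $F\colon M\to\R$ be smooth and invariant, and suppose that $\{F\leq c\}$ is compact. Suppose that at every critical point in $\{F\leq c\}$, the Hessian of $F$ is positive definite on a subspace of codimension at most $m$. Then every compact subset $K$ of $\{F<c\}$ lies in an invariant subspace $Y\subseteq M$ that is $\Gamma$-homotopy equivalent to a free $\Gamma$-CW complex of dimension at most $m$.
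\end{lemma}

\begin{proof}
	Let $f$ be the function induced by $F$ on the manifold $M/\Gamma$, and let $Z$ be the compact set $\{f\leq c\}$. Choose $\kappa>0$ such that $F\leq c-4\kappa$ on $K$. Choose Morse functions $f_j$ with $|f_j-f|<\kappa$ everywhere, and with $f_j\to f$ in $C^2$ on compact sets.

	For large $j$, every critical point of $f_j$ in $Z$ has Morse index at most $m$. Otherwise a sequence of critical points of larger Morse index would converge to a critical point of $f$ in $Z$. In a chart around the limit the Hessians converge, so they are eventually positive definite on a subspace of codimension at most $m$, which is a contradiction.

	Fix such a $j$, and a regular value $c'\in(c-3\kappa,c-\kappa)$ of $f_j$. The set $\{f_j\leq c'\}$ is a closed subset of $Z$ and contains the image of $K$. It is therefore compact, and homotopy equivalent to a CW complex of dimension at most $m$. Let $Y$ be its preimage in $M$. Pulling this principal $\Gamma$-cover back to the CW complex gives a free $\Gamma$-CW complex that is $\Gamma$-homotopy equivalent to $Y$.
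\end{proof}

\section{Sublevel sets of multilinear functions}
\label{section-sublevel}

In this section $V$ is a set with $N\geq 2$ elements, $r\geq 2$ is an integer, and $B\colon V^r\to[0,1]$ is a symmetric function. We consider the function on $\calP^r$ given by
\[
	\delta(p^1,\ldots,p^r)=\sum_{v_1,\ldots,v_r}B(v_1,\ldots,v_r)\,p^1_{v_1}\cdots p^r_{v_r}.
\]
The defects of Definitions~\ref{definition-box} and~\ref{definition-hyper} are of this form. The set $\{\delta=0\}$ can have homology in degrees comparable to $N$. The next theorem shows that only a low-dimensional part of its topology persists to a higher level.

\begin{theorem}\label{theorem-sublevel}
	Let $0<\epsilon\leq 1$, and let $\Gamma$ be a group of permutations of the $r$ factors that acts freely on $\{\delta<\epsilon\}$. Then the inclusion $\{\delta=0\}\hookrightarrow\{\delta<\epsilon\}$ factors, up to equivariant homotopy, through a free $\Gamma$-CW complex of dimension at most
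	\[
		\frac{12\,r^3(r-1)\log^2N}{\epsilon}.
	\]
\end{theorem}

Two devices will keep us away from the boundary of $\calP^r$, both here and in section~\ref{section-degree}. The first is the \emph{barrier function}
\[
	\Lambda=-\sum_{i=1}^r\sum_{v\in V}\log p^i_v
\]
on $(\calP^\circ)^r$, which is non-negative and has compact sublevel sets. The second is the equivariant map $\iota_t\colon\calP^r\to\calP^r$, for $t\in[0,1]$, that replaces every coordinate $p^i_v$ by $(1-t)p^i_v+t/N$. For $t>0$ its image is a compact subset of $(\calP^\circ)^r$. The effect of $\iota_t$ is to replace each of the $r$ samples by a uniform one with probability $t$, so that
\begin{equation}\label{equation-push}
	\delta\circ\iota_t\leq\delta+rt.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem-sublevel}]
	Let $M=(\calP^\circ)^r\cap\{\delta<\epsilon\}$, and let $K$ be the image of $\{\delta=0\}$ under $\iota_t$, where $t=\epsilon/(4r)$. By~\eqref{equation-push}, $K$ is a compact subset of $M$ on which $\delta\leq\epsilon/4$. Moreover the maps $\iota_s$ for $0\leq s\leq t$ form an equivariant homotopy, inside $\{\delta<\epsilon\}$, from the inclusion to a map with image $K$.

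	Choose $\eta>0$ such that $\eta\Lambda<\epsilon/4$ on $K$, put $\theta=\epsilon/(4r\log N)$, and define an invariant function on $M$ by
	\[
		F=\delta+\theta\sum_{i,v}p^i_v\log p^i_v+\eta\Lambda.
	\]
	The entropy of a probability vector lies in $[0,\log N]$, so the middle term lies in $[-\epsilon/4,0]$. Consequently $K\subseteq\{F<\epsilon/2\}$. On $\{F\leq\epsilon/2\}$ we have $\delta\leq 3\epsilon/4$ and $\eta\Lambda\leq 3\epsilon/4$. These two conditions define a compact subset of $M$, and so $\{F\leq\epsilon/2\}$ is compact.

	Fix a point of $\{F\leq\epsilon/2\}$. For $i\neq j$ let $B^{ij}_{uv}\in[0,1]$ be the expected value of $B$ given that the $i$th sample is $u$ and the $j$th sample is $v$. The Hessian of $F$, evaluated on a tangent vector $x=(x^i_v)$, is
	\[
		\sum_{i,v}\left(\frac{\theta}{p^i_v}+\frac{\eta}{(p^i_v)^2}\right)(x^i_v)^2
		+\sum_{i\neq j}\sum_{u,v}B^{ij}_{uv}\,x^i_ux^j_v.
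	\]
	Write $x^i_v=(p^i_v)^{1/2}\xi^i_v$. Then the Hessian is at least $\theta\|\xi\|^2+\xi^TW\xi$, where $W$ is the symmetric $rN\times rN$ matrix with entries $(p^i_up^j_v)^{1/2}B^{ij}_{uv}$ for $i\neq j$, and with zero diagonal blocks. The sum of the squares of the eigenvalues of $W$ is
	\[
		\sum_{i\neq j}\sum_{u,v}p^i_up^j_v(B^{ij}_{uv})^2
		\leq\sum_{i\neq j}\sum_{u,v}p^i_up^j_vB^{ij}_{uv}
		=r(r-1)\delta\leq\tfrac34\,r(r-1)\epsilon.
	\]
	So the number of eigenvalues that are at most $-\theta$ does not exceed
	\[
		\frac{3r(r-1)\epsilon}{4\theta^2}=\frac{12\,r^3(r-1)\log^2N}{\epsilon}.
	\]
	The Hessian is positive definite on the tangent vectors for which $\xi$ is orthogonal to the corresponding eigenvectors. Lemma~\ref{lemma-morse}, with $c=\epsilon/2$, completes the proof.
\end{proof}

\begin{remark}[Persistent homology]
	Taking $\Gamma$ to be trivial, we obtain a statement about the barcode of the sublevel set filtration of $\delta$. A bar in degree $k\geq 1$ that begins at $0$ has length at most $12r^3(r-1)(\log N)^2/k$.
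\end{remark}

\section{Topological bounds and the number of vertices}
\label{section-clique}

We now apply Theorem~\ref{theorem-sublevel} to graphs and hypergraphs. In each case it is enough to find a level below which the action is free.

\subsection{Graphs}

\begin{theorem}\label{theorem-order}
	Every graph $G$ with $N$ vertices satisfies
	\[
		\tau(G)\leq 2+96\,\omega(G)\log^2N\leq 100\,\omega(G)\log^2N.
	\]
\end{theorem}

\begin{proof}
	The fixed points of the involution on $\calP^2$ are the pairs $(p,p)$, and by Theorem~\ref{theorem-ms} none of them lies in $\{\delta<1/\omega(G)\}$. Theorem~\ref{theorem-sublevel}, with $r=2$ and $\epsilon=1/\omega(G)$, gives the first inequality. The second holds because $N\geq\omega(G)\geq 2$.
\end{proof}

The first corollary applies to $\tau$ itself. It also applies to the bounds in which the index is replaced by the coindex or by the Stiefel--Whitney height, since these lie between $\omega$ and $\tau$.

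\begin{corollary}[Hardness of approximation]
	Let $f$ be a graph parameter with $\omega\leq f\leq\tau$, and let $0<\epsilon<1$. Then it is NP-hard to approximate $f$ within a factor of $N^{1-\epsilon}$ on graphs with $N$ vertices.
\end{corollary}

\begin{proof}
	By Theorem~\ref{theorem-order}, such an approximation determines $\omega$ within a factor of $100N^{1-\epsilon}\log^2N$, which is at most $N^{1-\epsilon/2}$ for large $N$. Zuckerman~\cite{Zuckerman}, derandomising a theorem of H\aa stad~\cite{Hastad}, proved that for every $\epsilon'>0$ it is NP-hard to approximate the clique number within a factor of $N^{1-\epsilon'}$.
\end{proof}

\begin{corollary}[Graphs on which the bound is attained]
	If $G$ has $N$ vertices and $\chi(G)=\tau(G)$, then $G$ has a clique or an independent set with at least $\sqrt N/(10\log N)$ vertices.
\end{corollary}

\begin{proof}
	If $\alpha$ is the largest size of an independent set, then $N\leq\alpha\chi(G)\leq 100\,\alpha\,\omega(G)\log^2N$.
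\end{proof}

\begin{remark}[The theta function]
	The theta function~\cite{LovaszTheta} of the complementary graph satisfies $\omega(G)\leq\vartheta(\overline G)\leq\chi(G)$, and can be approximated to any given accuracy by semidefinite programming. Theorem~\ref{theorem-order} shows that $\tau(G)\leq 100\,\vartheta(\overline G)\log^2N$.
\end{remark}

\subsection{Hypergraphs}

\begin{theorem}\label{theorem-hypergraph}
	Let $r$ be a prime, and let $H$ be an $r$-uniform hypergraph with $N$ vertices and clique number $\omega$. Then
	\[
		\ind X(H)\leq 24\,r^4\,\omega^{r-1}\log^2N.
	\]
\end{theorem}

\begin{proof}
	Let $p\in\calP$ and write $d=\delta(p,\ldots,p)$. Take $2\omega$ independent samples from $p$, and call a set of $r$ of the samples \emph{bad} if they are not the distinct vertices of an edge. The expected number of bad sets is $\binom{2\omega}{r}d$.

	There are always at least $\omega$ bad sets. Otherwise, discarding one sample from each would leave at least $\omega+1>r$ samples with no bad set among them. These would be distinct and would form a clique, which is impossible. Therefore
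	\[
		d\geq\omega\binom{2\omega}{r}^{-1}\geq\frac{r!}{2^r\omega^{r-1}}\geq\frac{1}{2\omega^{r-1}}.
	\]
	Since $r$ is prime, $\Z/r$ acts freely on $\calP^r$ away from the points $(p,\ldots,p)$. So Theorem~\ref{theorem-sublevel} applies with $\epsilon=1/(2\omega^{r-1})$.
\end{proof}

\section{Topological bounds and the maximum degree}
\label{section-degree}

In this section we replace the number of vertices in Theorem~\ref{theorem-order} by the ratio of the degree to the clique number. We first state the upper bound and the accompanying lower bound, and then prove them both. Throughout, $w$ and $D$ are integers with $2\leq w\leq D$, and
\[
	E=1+\log(D/w).
\]

\subsection{The upper bound}

\begin{theorem}\label{theorem-degree}
	Let $G$ be a graph with clique number at most $w$, in which every vertex has degree less than $D$. Then
	\[
		\tau(G)\leq 2^{17}\,wE^2.
	\]
\end{theorem}

Taking $w=\omega(G)$ and $D=\Delta+1$ gives the statement in the introduction, which we may rearrange as follows.

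\begin{corollary}
	The maximum degree $\Delta$ of any graph $G$ satisfies
	\[
		\Delta+1\geq\omega(G)\exp\left(2^{-9}\sqrt{\tau(G)/\omega(G)}-1\right).
	\]
\end{corollary}

\subsection{Joins of Kneser graphs}

The upper bound is within a factor $O(E)$ of the truth, for every choice of $w$ and $D$.

\begin{proposition}\label{proposition-lower}
	There is a graph $G$ with clique number at most $w$ and with at most $D$ vertices such that $\tau(G)\geq wE/10$.
\end{proposition}

\subsection{Proofs}

The entropy used in section~\ref{section-sublevel} varies over a range of $\log N$, which is now too large. We will use a truncated version, which curves like the entropy only at coordinates between $a$ and $b$, where
\[
	b=\frac1w,\qquad a=\frac{b}{D}.
\]
Fewer than $w$ coordinates can exceed $b$, so those can be discarded. The small coordinates may be arbitrarily numerous, but at a critical point the barrier function will supply the missing curvature for all except $2D$ of them.

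Fix a graph $G$ as in Theorem~\ref{theorem-degree}. For $x\geq 0$ and $p\in\calP$ define
\[
	\psi(x)=\int_0^x\log\frac{s+b}{s+a}\,ds,
	\qquad
	R(p)=\sum_{v\in V}\psi(p_v).
\]
Since $a\leq b/2$, we have
\begin{equation}\label{equation-psi}
	0\leq\psi'\leq\log D,\qquad \psi''<0,\qquad
	-\psi''(x)\geq\frac{1}{4(x+a)}\ \text{ for }x\leq b,
\end{equation}
the last two because $-\psi''(x)=(b-a)/((x+a)(x+b))$. Since $w\geq 2$, we also have
\begin{equation}\label{equation-blogd}
	b\log D=\frac{\log w}{w}+\frac{E-1}{w}\leq\frac E2.
\end{equation}
For $q\in\calP$ put
\[
	U(q)=\{v\in V:(Bq)_v\leq\tfrac12\}.
\]
The number $1-(Bq)_v$ is the $q$-measure of the neighbourhood of $v$. These numbers have sum $\sum_uq_u\deg(u)\leq D$, and so
\begin{equation}\label{equation-near}
	\#U(q)\leq 2D.
\end{equation}

\begin{lemma}\label{lemma-range}
	If $p,q\in\calP^\circ$ and $\delta(p,q)\leq b$, then $0\leq R(p)\leq 4E$.
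\end{lemma}

\begin{proof}
	The lower bound is clear. Write $U=U(q)$. Since $\delta(p,q)=\sum_vp_v(Bq)_v$, the vertices outside $U$ have $p$-measure at most $2b$. By~\eqref{equation-psi} and~\eqref{equation-blogd} they contribute at most $2b\log D\leq E$ to $R(p)$.

	For the remaining vertices we use the estimate
	\begin{align*}
		\psi(x)\leq\int_0^x\log\frac{s+b}{s}\,ds
		&=x\log(1+b/x)+b\log(1+x/b)\\
		&\leq x\log(1+b/x)+x.
	\end{align*}
	Concavity of the logarithm and~\eqref{equation-near} give
	\[
		\sum_{v\in V}p_v\log\left(1+\frac{b\,\mathbf 1_U(v)}{p_v}\right)
		\leq\log(1+b\,\#U)\leq\log\frac{3D}{w}.
	\]
	So the vertices in $U$ contribute at most $1+\log(3D/w)=E+\log 3\leq 3E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-degree}]
	Let $M=(\calP^\circ)^2\cap\{\delta<b\}$. By Theorem~\ref{theorem-ms} the involution acts freely on $M$. Let $K$ be the image of $\Hom(K_2,G)$ under $\iota_{b/8}$. By~\eqref{equation-push} this is a compact subset of $M$ on which $\delta\leq b/4$. Choose $\eta>0$ such that $\eta\Lambda<b/4$ on $K$, put $\theta=b/(32E)$, and define an invariant function on $M$ by
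	\[
		F(p,q)=\delta(p,q)-\theta R(p)-\theta R(q)+\eta\Lambda(p,q).
	\]
	Lemma~\ref{lemma-range} shows that $0\leq\theta R(p)+\theta R(q)\leq b/4$ on $M$. Hence $K\subseteq\{F<b/2\}$. On $\{F\leq b/2\}$ we have $\delta\leq 3b/4$ and $\eta\Lambda\leq 3b/4$, so this set is compact.

	Let $(p,q)$ be a critical point in $\{F\leq b/2\}$. The Hessian there is
	\[
		Q(x,y)=\sum_vh_vx_v^2+\sum_vk_vy_v^2+2x^TBy,
	\]
	where $h_v=-\theta\psi''(p_v)+\eta/p_v^2$, and $k_v$ is defined in the same way using $q$. Define vectors
	\[
		\tilde p=p+a\mathbf 1_{U(q)},\qquad\tilde q=q+a\mathbf 1_{U(p)}.
	\]
	We claim that
	\begin{equation}\label{equation-curvature}
		h_v\geq\frac{\theta}{4\tilde p_v}\ \text{ if }p_v\leq b,
		\qquad
		k_v\geq\frac{\theta}{4\tilde q_v}\ \text{ if }q_v\leq b.
	\end{equation}
	By symmetry it suffices to prove the first inequality. For $v\in U(q)$ it follows from~\eqref{equation-psi}. For the other vertices we use the fact that $(p,q)$ is critical, which means in particular that the number
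	\[
		\lambda=(Bq)_v-\theta\psi'(p_v)-\frac{\eta}{p_v}
	\]
	does not depend on $v$. Multiplying by $p_v$ and summing over $v$ gives $\lambda\leq\delta(p,q)\leq 3b/4\leq 3/8$. Also $\theta\psi'(p_v)\leq\theta\log D\leq 1/64$, by~\eqref{equation-psi} and~\eqref{equation-blogd}. So for $v\notin U(q)$ we have
	\[
		\frac{\eta}{p_v}>\frac12-\frac1{64}-\frac38>\frac1{64}\geq\theta.
	\]
	Thus $h_v\geq\theta/p_v=\theta/\tilde p_v$, and the claim is proved.

	Now let $W$ be the matrix with entries $W_{uv}=(\tilde p_u\tilde q_v)^{1/2}B_{uv}$. By~\eqref{equation-near}, each of $\tilde p-p$ and $\tilde q-q$ has total mass at most $2aD=2b$. The entries of $B$ are $0$ and $1$, so the sum of the squares of the singular values of $W$ is
	\[
		\tilde p^{\,T}B\tilde q\leq\delta(p,q)+2b+2b+4b^2\leq 7b.
	\]
	The number of singular values that are at least $\theta/4$ is therefore at most
	\[
		\frac{112\,b}{\theta^2}=112\cdot 2^{10}\,wE^2.
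	\]

	Given a tangent vector $(x,y)$, write $x_v=\tilde p_v^{1/2}\xi_v$ and $y_v=\tilde q_v^{1/2}\zeta_v$. Let $T$ be the space of tangent vectors that satisfy the following conditions.
	\begin{itemize}
		\item $x_v=0$ whenever $p_v>b$, and $y_v=0$ whenever $q_v>b$.
		\item $\xi$ is orthogonal to the left singular vectors of $W$ whose singular values are at least $\theta/4$.
	\end{itemize}
	A probability vector has at most $w-1$ coordinates that exceed $b$, so $T$ has codimension at most
	\[
		m=2(w-1)+112\cdot 2^{10}\,wE^2.
	\]
	Choose $\sigma\in[0,\theta/4)$ to be an upper bound for the remaining singular values. For $(x,y)\in T$, the inequalities~\eqref{equation-curvature} give
	\[
		Q(x,y)\geq\frac\theta4\bigl(\|\xi\|^2+\|\zeta\|^2\bigr)+2\xi^TW\zeta
		\geq\left(\frac\theta4-\sigma\right)\bigl(\|\xi\|^2+\|\zeta\|^2\bigr),
	\]
	so that $Q$ is positive definite on $T$.

	Lemma~\ref{lemma-morse}, with $c=b/2$, now shows that $\ind K\leq m$. Since $\iota_{b/8}$ is equivariant, we conclude that
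	\[
		\tau(G)\leq m+2=2w+112\cdot 2^{10}\,wE^2\leq 2^{17}\,wE^2.\qedhere
	\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition-lower}]
	Put $\ell=\lfloor w/2\rfloor$ and $k=1+\lfloor\log_8(D/w)\rfloor$. The graph $G_0=\KG(3k-1,k)$ has no triangles, and has at most $2^{3k-2}=2\cdot 8^{k-1}$ vertices. Let $G$ consist of $\ell$ copies of $G_0$, with all possible edges added between different copies. Then $G$ has clique number $2\ell\leq w$, and has at most $w\,8^{k-1}\leq D$ vertices.

	By Example~\ref{example-kneser}, the box complex of each copy receives an equivariant map from $S^{k-1}$. A convex combination of pairs of defect $0$, one from each copy, has defect $0$ in $G$. So the join of the $\ell$ spheres, which is $S^{\ell k-1}$, maps equivariantly to $\Hom(K_2,G)$, and hence $\tau(G)\geq\ell k+1$. Finally $\ell\geq w/3$ and $E<1+k\log 8\leq 3.1\,k$, so that $\ell k\geq wE/10$.
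\end{proof}

\end{document}
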